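\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\law}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\dtv}{d_{TV}}
\newcommand{\proof}{\noindent{\bf Proof.}\quad}
\newcommand{\ep}{\hfill$\Box$\medskip}

\title{Local smoothness of first passage times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T$ be the passage time between two points at distance~$n$ in
first-passage percolation on~$\Z^d$, $d\ge2$. We ask whether the
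distribution of~$T$ is regular on the scale of a single edge weight.
Under the usual restriction on the atom at the smallest weight, and
with no moment conditions, adding a constant~$h$ to~$T$ is shown to
change the joint law of~$T$ and the geodesic by $O(n^{-c/d})$ in total
variation. This holds for every real~$h$ if the weights have an
absolutely continuous component. For discrete weights, it holds exactly
when $h$ lies in the group generated by the differences of the atoms.
In particular, aperiodic integer weights make~$T$ asymptotically uniform
modulo any~$q$, independently of the geodesic. The proof represents the
law of~$T$ as a mixture of log-concave lattice distributions of
polynomial width.
\end{abstract}

\section{Introduction}\label{intro}

A sum~$S_n$ of $n$ independent and identically distributed integer valued
random variables is insensitive to small shifts. If the differences of
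the possible values of a summand have greatest common divisor~$1$, then
\begin{equation}\label{iid}
 \dtv\bigl(\law(S_n+1),\law(S_n)\bigr)=O(n^{-1/2}),
\end{equation}
where $\law$ denotes distribution and $\dtv(Q,Q'):=\sup_A|Q(A)-Q'(A)|$.
One proof extracts a fair Bernoulli variable from a positive proportion
of the summands, and conditions on everything else (Mineka~1973,
McDonald~1979). Estimates of this kind carry the information about
individual probabilities that a weak limit theorem lacks. They are a
basic ingredient of discrete approximation in total variation
(Barbour \&~Xia~1999), and they extend to dependent sums in which
conditionally independent summands can be found (R\"ollin~2005).

For a minimum of many overlapping sums, the position is quite different.
The standard example is first-passage percolation. The edges of~$\Z^d$,
$d\ge2$, carry independent weights~$\omega_e$ with a common
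distribution~$\nu$ on~$[0,\infty)$, and the passage time $T:=T(0,x)$ is
the infimum of $\sum_{e\in\sigma}\omega_e$ over paths~$\sigma$ from~$0$
to~$x$. A self-avoiding path attaining the infimum is a geodesic. Here,
the variables that contribute to~$T$ are selected according to their
values, and increasing even one of them may change the selection.

The analogue of~\eqref{iid} requires at least that
\begin{equation}\label{smallball}
 \sup_t\pr(t\le T\le t+1)\to0\qquad\mbox{as }\ n:=\|x\|_1\to\infty.
\end{equation}
In the plane, \eqref{smallball} was proved for exponential weights by
Pemantle \&~Peres~(1994), conjectured more generally by Ahlberg \&~de la
Riva~(2023), and proved for absolutely continuous weights by
Elboim~(2024), with rate $(\log n)^{-1/2}$. Logarithmic lower bounds on
the planar fluctuations are due to Newman \&~Piza~(1995),
Chatterjee~(2019), Damron, Hanson, Houdr\'e \&~Xu~(2020) and Bates
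\&~Chatterjee~(2020). For $d\ge3$, we know of no published proof
of~\eqref{smallball}; see Auffinger, Damron \&~Hanson~(2017) for the
background. Moreover, no bound on the spread of~$T$ can tell us whether
neighbouring values are about equally likely. As far as we know, it has
not been decided, even for weights in $\{1,2\}$ on~$\Z^2$, whether $T$ is
even with probability tending to~$1/2$. This paper answers such local
questions in every dimension.

Writing $r$ for the minimum of the support of~$\nu$, we assume throughout
that
\begin{equation}\label{useful}
 \nu\{r\}<p_c\quad\mbox{if } r=0,\qquad\quad
 \nu\{r\}<\vec p_c\quad\mbox{if } r>0,
\end{equation}
where $p_c$ and $\vec p_c$ are the critical probabilities for ordinary and
oriented bond percolation on~$\Z^d$. This is the condition of van den Berg
\&~Kesten~(1993). It cannot simply be omitted, since a large atom at~$r$
leads to bounded fluctuations in some directions (Zhang~2008). Call
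$h>0$ \emph{admissible} if $\nu$ and its translate by~$h$ are not mutually
singular, and let~$H$ be the subgroup of~$\R$ generated by the admissible
numbers. Thus $H$ contains the difference of any two atoms of~$\nu$. If
$\nu$ has an absolutely continuous component, then all small~$h$ are
admissible, and $H=\R$. Let $\pi$ be the geodesic from~$0$ to~$x$, with ties
broken by the fixed rule given in Section~\ref{bits}. We show that, for
every $h\in H$,
\begin{equation}\label{mainbound}
 \dtv\bigl(\law(\pi,T+h),\law(\pi,T)\bigr)=O(n^{-\alpha}),
 \qquad \alpha:=10^{-6}/d,
\end{equation}
uniformly in the direction of~$x$. The precise statements are Theorems
\ref{Th-1} and~\ref{Th-2}. For discrete~$\nu$, the distance
in~\eqref{mainbound} equals~$1$ whenever $h\notin H$.

The argument starts, as for~\eqref{iid}, by embedding Bernoulli variables
in the weights. Given the geodesic, those lying on it are no longer
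independent, but are uniformly distributed on a set defined by upper
bounds on their sums over intervals. This makes their total log-concave,
so that it is smooth as soon as it is widely spread. The spread comes from
the fact that a geodesic cut in two can be recovered from the position of
the cut, for which there are only polynomially many choices.

Section~\ref{down} contains the two combinatorial lemmas on which the
proof rests; neither involves percolation. In Section~\ref{bits}, we
construct the Bernoulli variables and verify the hypotheses of the lemmas.
The theorems and their consequences are proved in Section~\ref{main},
which ends with a discussion of periodic weights and of what remains open.

\section{Sums over down-sets}\label{down}

For $y\in\{0,1\}^m$, write $|y|:=\sum_t y_t$. A set $\cD\subset\{0,1\}^m$ is a
\emph{down-set} if $y\in\cD$ and $w\le y$ imply that $w\in\cD$. It is an
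\emph{interval system} if
\begin{equation}\label{interval}
 \cD=\Bigl\{y\in\{0,1\}^m:\ \sum_{t=i+1}^j y_t\le c_{ij}
 \ \mbox{ for all } 0\le i<j\le m\Bigr\}
\end{equation}
for some $c_{ij}\in\{0,1,\ldots,\infty\}$. Every interval system is a
non-empty down-set. The first lemma is a one-dimensional relative of the
log-concavity of height differences in convex gradient models
(Sheffield~2005).

\begin{lemma}\label{logconcave}
Let $Y$ be uniform on an interval system~$\cD$. Put $p(s):=\pr(|Y|=s)$,
and let $\rho:=p(s_0)$ be the largest value of~$p$. Then $p$ is log-concave,
and
\begin{equation}\label{tvrho}
 \dtv\bigl(\law(|Y|+1),\law(|Y|)\bigr)=\rho .
\end{equation}
Furthermore, any random element~$Y'$ of~$\cD$ such that
$\pr(Y'=y)\le Q/\#\cD$ for all~$y$ satisfies
\begin{equation}\label{tail}
 \ex\bigl||Y'|-s_0\bigr|\le 8\rho^{-1}\log(20Q).
\end{equation}
\end{lemma}

\proof
Consider the integer sequences $(S_0,\ldots,S_m)$ with increments in
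$\{0,1\}$ and with $S_j-S_i\le c_{ij}$ for all $i<j$. They form a
distributive lattice under the coordinatewise minimum and maximum. For
finite subsets $\mathcal X,\mathcal Y$ of such a lattice, Daykin's inequality
(Ahlswede \&~Daykin~1978) states that
\[
 \#\mathcal X\,\#\mathcal Y\le
 \#(\mathcal X\wedge\mathcal Y)\,\#(\mathcal X\vee\mathcal Y),
\]
where the sets on the right consist of all pairwise meets and joins. Let
$\mathcal X$ be the sequences with $(S_0,S_m)=(0,s+1)$, and $\mathcal Y$ those
with $(S_0,S_m)=(1,s)$. The meets have end values $(0,s)$ and the joins
$(1,s+1)$, so that $p(s+1)p(s-1)\le p(s)^2$. The support of~$p$ is an
interval, because $\cD$ is a down-set. Hence $p$ is log-concave, and in
particular unimodal, which gives~\eqref{tvrho}.

Put $R:=\lceil e/\rho\rceil$, so that $\rho R\le e+1$. Unimodality gives
$p(s_0\pm R)\le1/(R+1)\le\rho/e$, and log-concavity then gives
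$p(s_0\pm t)\le\rho e^{-t/R}$ for $t\ge R$. Thus
\[
 \ex\exp\Bigl\{\frac{\bigl||Y|-s_0\bigr|}{2R}\Bigr\}
 \le e^{1/2}+2\rho\sum_{t\ge R}e^{-t/(2R)}
 \le e^{1/2}+8\rho Re^{-1/2}<20 .
\]
The corresponding expectation for~$Y'$ is at most $20Q$, and \eqref{tail}
follows from Jensen's inequality, since $2R\le8/\rho$.
\ep

In view of~\eqref{tail}, we can show that $\rho$ is small by removing many
ones from a typical element of~$\cD$, provided that the law of the result
is not too concentrated. The next lemma does this, for any down-set that
is not too far from being a product. Let $\cA_z$ and~$\cB_z$ be the
projections of~$\cD$ onto the first~$z$ and the last $m-z$ coordinates.
Fix $N:=256$. Given positive integers $k$ and~$L$ with $LN^k\le m$, call the
intervals $\{(t-1)L+1,\ldots,tL\}$, $1\le t\le N^k$, the \emph{leaves}, and
let $\cD^*$ consist of the elements of~$\cD$ that have a one in every leaf.

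\begin{lemma}\label{lowering}
Let $\cD$ be a non-empty down-set, and suppose that $\log(2L+2)\le k$. Assume
that, for some $\Lambda\ge1$,
\begin{equation}\label{hyp}
 \#\cD^*\ge\tfrac12\#\cD\qquad\mbox{and}\qquad
 \sum_{t=1}^{N^k}\#\cA_{tL}\,\#\cB_{tL}\le 2^{-k-1}e^{\Lambda k}\,\#\cD .
\end{equation}
Put $\Gamma:=20N\Lambda$. Then there are random elements $Y^*$ and~$W$ of~$\cD$,
with $Y^*$ uniform on~$\cD^*$, such that
\[
 \ex(|Y^*|-|W|)\ge 2^{k/\Gamma}\qquad\mbox{and}\qquad
 \max_w\pr(W=w)\le e^{2\Gamma k}/\#\cD .
\]
\end{lemma}

The ones are removed by a recursive random rule, whose cost measures how
hard it is to undo. At each scale, the rule acts in a randomly chosen
sub-block. If this is cheap, it can act in a second sub-block as well,
and the number of ones removed typically doubles. If it is expensive,
the chosen sub-block can usually be recognized afterwards, and the cost
goes down. The device used for recognition fails only at scales at which a
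certain potential grows, and \eqref{hyp} limits the number of these.

\medskip
\proof
The proof has three steps: the construction, the verification of its
coding inequality, and an averaging over scales.

\smallskip
\emph{Step 1: the construction.}
The blocks of level~$0$ are the leaves. For $1\le j\le k$, the blocks of
level~$j$ are obtained by grouping those of level $j-1$, in order, $N$ at
a time. The single block of level~$k$ is denoted by~$J$. To each block~$I$
we attach a finite set of seeds~$\xi$, with positive
probabilities~$p_I(\xi)$, and three functions of $y\in\{0,1\}^m$: a
map $\Phi_I(y,\xi)\in\{0,1\}^m$, a cost $\kappa_I(y,\xi)\in\R$ and a potential
$U_I(y)\ge0$. They are to have the following properties.
\begin{itemize}
\item[(a)] $\Phi_I(y,\xi)\le y$, with equality at all coordinates outside~$I$.
\item[(b)] The restriction of $\Phi_I(y,\xi)$ to~$I$, and the numbers
$\kappa_I(y,\xi)$ and $U_I(y)$, depend on~$y$ only through the coordinates up
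to~$\max I$.
\item[(c)] For every $w\in\{0,1\}^m$,
\[
 \sum_{(y,\xi):\,\Phi_I(y,\xi)=w}p_I(\xi)\,e^{-\kappa_I(y,\xi)}\le1 .
\]
\end{itemize}
For a function $f$ on $\{0,1\}^m$, define
\[
 P_If(w):=\sum_{(y,\xi):\,\Phi_I(y,\xi)=w}p_I(\xi)f(y).
\]
By (a) and~(b), if $f$ depends only on the first $z\ge\max I$ coordinates,
then so does $P_If$, and the two functions have the same sum
over~$\{0,1\}^z$.

For a leaf~$I$, there is just one seed. The map $\Phi_I$ changes the first
one in~$I$, if there is any, into a zero, and
\[
 \kappa_I:=\log(L+1),\qquad
 U_I(y):=\mathbf 1\{(y_1,\ldots,y_z)\in\cA_z\},\quad\mbox{where } z=\max I .
\]
No $w$ has more than $L+1$ preimages, so (a)--(c) hold.

Now let $B$ be the union of the successive blocks $I_1,\ldots,I_N$ of the
level below, and abbreviate the subscript~$I_i$ to~$i$. Set
\begin{equation}\label{Udef}
 V_i:=P_iU_{i+1}\quad(1\le i<N),\qquad\quad
 U_B:=\sum_{i=1}^NU_i+\sum_{i=1}^{N-1}V_i .
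\end{equation}
Say that $y$ is \emph{balanced} in~$B$ if
\[
 U_B(y)<e^{\Gamma/2}\min_{1\le l\le N}U_l(y).
\]
Given $y$ and a seed~$\xi_i$ for~$I_i$, say that the index~$i$ is
\emph{cheap} if $i<N$ and
\[
 V_i\bigl(\Phi_i(y,\xi_i)\bigr)<e^{\Gamma}U_{i+1}(y).
\]
This depends on~$y$ only through the coordinates up to $\max I_{i+1}$.

A seed for~$B$ is $\xi=(i,i',\xi_1,\ldots,\xi_N)$. Its components are
independent, with $i$ and~$i'$ uniform on $\{1,\ldots,N\}$, and with $\xi_l$
distributed according to~$p_l$. There are three mutually exclusive cases.
\begin{itemize}
\item[(D)] Both $i$ and $i'$ are cheap, and $|i-i'|\ge2$. Then
$\Phi_B(y,\xi)$ agrees with $\Phi_i(y,\xi_i)$ on~$I_i$, with
$\Phi_{i'}(y,\xi_{i'})$ on~$I_{i'}$, and with~$y$ elsewhere.
\item[(R)] The index $i$ is not cheap, $2\le i\le N-1$, and $y$ is balanced
in~$B$. Then $\Phi_B(y,\xi):=\Phi_i(y,\xi_i)$.
\item[(O)] Neither (D) nor (R) holds. Again $\Phi_B(y,\xi):=\Phi_i(y,\xi_i)$.
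\end{itemize}
The cost is
\begin{equation}\label{kappadef}
 \kappa_B(y,\xi):=\kappa_i(y,\xi_i)+\log3+\Gamma\,\mathbf 1_{\rm (D)}
 -\log(N/2)\,\mathbf 1_{\rm (R)} .
\end{equation}
Properties (a) and~(b) for~$B$ follow from those for the~$I_l$.

\smallskip
\emph{Step 2: property {\rm(c)}.}
Fix~$w$. We show that each of the three cases contributes at most~$1/3$ to
the sum in~(c) for~$B$. In case~(O), this follows by averaging (c)
for~$I_i$ over~$i$.

In case~(R), the vector $w$ almost determines~$i$. Indeed, suppose that
$w=\Phi_i(y,\xi_i)$ arises in this case. Then $y$ and~$w$ agree to the left
of~$I_i$, and so $U_1(w)=U_1(y)$. Since $i$ is not cheap and $y$ is balanced,
\[
 V_i(w)\ge e^{\Gamma}U_{i+1}(y)>e^{\Gamma/2}U_B(y)\ge e^{\Gamma/2}U_1(w).
\]
For $l\le i-2$, the function $V_l$ involves only coordinates to the left
of~$I_i$, whence
\[
 V_l(w)=V_l(y)\le U_B(y)<e^{\Gamma/2}U_1(w).
\]
The smallest $l$ with $V_l(w)>e^{\Gamma/2}U_1(w)$ is therefore $i-1$ or~$i$.
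Thus at most two values of~$i$ can contribute. Each has probability~$1/N$,
and (c) for~$I_i$ bounds the total contribution by
$\frac13\cdot\frac N2\cdot\frac2N=\frac13$.

For case~(D), note first that, for every $l$ and~$w'$,
\begin{equation}\label{cheap}
 \sum_{(y,\xi_l):\,\Phi_l(y,\xi_l)=w'}
 p_l(\xi_l)\,e^{-\Gamma}\,\mathbf 1\{l\mbox{ is cheap}\}\le1 .
\end{equation}
For $l=N$, or if $V_l(w')=0$, no term is cheap. Otherwise, each term is at
most $p_l(\xi_l)U_{l+1}(y)/V_l(w')$, and these add up to~$1$. Now fix $i$
and~$i'$ with $|i-i'|\ge2$. It is enough to show that the sum of
\begin{equation}\label{product}
 \bigl\{p_i(\xi_i)e^{-\kappa_i(y,\xi_i)}\bigr\}\,
 \bigl\{p_{i'}(\xi_{i'})e^{-\Gamma}\mathbf 1\{i'\mbox{ is cheap}\}\bigr\},
\end{equation}
over the $(y,\xi_i,\xi_{i'})$ for which the recipe in~(D) yields~$w$, is at
most~$1$. Let $l<l'$ be the two indices in increasing order. Outside
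$I_l\cup I_{l'}$, the vector~$y$ equals~$w$. Since $l+1<l'$, neither the
factor in~\eqref{product} belonging to~$l$ nor the restriction of
$\Phi_l(y,\xi_l)$ to~$I_l$ depends on the coordinates in~$I_{l'}$. Hold
$y|_{I_l}$ and~$\xi_l$ fixed, and sum over $y|_{I_{l'}}$ and~$\xi_{l'}$. The
condition to be met is that $\Phi_{l'}(y,\xi_{l'})=w'$, where $w'$ is~$w$ with
$y|_{I_l}$ substituted on~$I_l$. The factor belonging to~$l'$ thus sums to at
most~$1$, by (c) or by~\eqref{cheap}. The other factor can be evaluated
at~$w'$ in place of~$y$, and $\Phi_l(w',\xi_l)=w$, so it too sums to at
most~$1$. This proves~(c).

\smallskip
\emph{Step 3: averaging.}
Let $Y^*$ be uniform on~$\cD^*$. Independently, choose a block~$B$ of
level~$j\ge1$ uniformly at random, and a seed for it. Write $a_j$ and~$e_j$
for the probabilities of cases (D) and~(R), $c_j$ for the probability that
$i$ is cheap, and $b_j$ for the probability that $Y^*$ is not balanced
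in~$B$. Let $\bar a,\bar e,\bar c,\bar b$ be their averages over $1\le j\le k$.
We shall repeatedly use the fact that $I_i$ is a uniformly chosen block of
level $j-1$, that $\xi_i$ is distributed as its seed, and that both are
independent of~$Y^*$.

We begin by bounding~$\bar b$. By induction from~\eqref{Udef}, the potential
of a block~$I$ of level~$j$ is a sum $U_I=\sum_zU_{I,z}$ over the right
endpoints~$z$ of the leaves in~$I$, where $U_{I,z}\ge0$ depends only on the
first~$z$ coordinates and has sum at most $2^j\#\cA_z$ over $\{0,1\}^z$. The
inductive step is $U_{B,z}=U_{l,z}+P_{l-1}U_{l,z}$ for $z\in I_l$, the second
term being absent if $l=1$. Since $\cD\subset\{0,1\}^z\times\cB_z$, it follows
from~\eqref{hyp} that
\[
 \ex U_J(Y^*)\le\frac2{\#\cD}\sum_{t=1}^{N^k}2^k\,\#\cA_{tL}\,\#\cB_{tL}
 \le e^{\Lambda k}.
\]
All the potentials are at least~$1$ on~$\cD$. Let $u_j$ be the mean of
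$\log U_B(Y^*)$ at level~$j$, so that $u_0=0$ and $u_k\le\Lambda k$. As in
Dekking \&~Host~(1991), we compare a maximum with an average: each of the
terms in
\[
 u_j-u_{j-1}=\ex\,\frac1N\sum_{l=1}^N\log\frac{U_B(Y^*)}{U_l(Y^*)}
\]
is non-negative, and at least one of the logarithms is $\Gamma/2$ or more
when $Y^*$ is not balanced. Hence $u_j-u_{j-1}\ge b_j\Gamma/(2N)=10\Lambda b_j$,
and
\begin{equation}\label{bbar}
 \bar b\le1/10 .
\end{equation}

Given $B$, $Y^*$ and $\xi_1,\ldots,\xi_N$, the indices $i$ and~$i'$ are
independent and uniform, so that both are cheap with probability at
least~$c_j^2$. Thus $a_j\ge c_j^2-3/N$. Also $e_j\ge1-c_j-b_j-2/N$. Averaging
over~$j$ and using~\eqref{bbar}, we obtain
\begin{equation}\label{ebar}
 \bar e\ge\frac9{10}-\frac2N-\sqrt{\bar a+3/N}.
\end{equation}

Now let $\xi$ be a random seed for~$J$, and put $W:=\Phi_J(Y^*,\xi)$ and
$\kappa:=\kappa_J(Y^*,\xi)$. By~(a), $W\in\cD$. Summing (c) over $w\in\cD$ gives
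$\ex e^{-\kappa}\le\#\cD/\#\cD^*\le2$, and so $\ex\kappa\ge-\log2$. On the other
hand, \eqref{kappadef} gives
\[
 \ex\kappa=\log(L+1)+k\{\log3+\Gamma\bar a-\bar e\log(N/2)\}.
\]
Since $\log(2L+2)\le k$, we find that
\begin{equation}\label{budget}
 \bar e\,\log128\le1+\log3+\Gamma\bar a .
\end{equation}
If $\bar a\le1/\Gamma$, then, because $\Gamma\ge5120$, \eqref{ebar} gives
$\bar e\ge0.78$. The left side of~\eqref{budget} would then exceed~$3.7$,
while the right side would be at most~$3.1$. Therefore $\bar a>1/\Gamma$.

Let $K_I:=|Y^*|-|\Phi_I(Y^*,\xi)|$ be the number of ones removed in~$I$, using
a random seed for~$I$. It equals~$1$ for a leaf, because $Y^*\in\cD^*$. In
cases (R) and~(O), we have $K_B=K_i$. In case~(D),
\[
 \log K_B=\log(K_i+K_{i'})\ge\log2+\tfrac12(\log K_i+\log K_{i'}).
\]
As (D) is symmetric in $i$ and~$i'$, it follows that
$\ex\log K_B\ge\ex\log K_i+a_j\log2$. Hence
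\[
 \ex(|Y^*|-|W|)=\ex K_J\ge\exp(\ex\log K_J)\ge2^{k\bar a}\ge2^{k/\Gamma}.
\]
Finally, $\kappa\le\log(L+1)+k(\Gamma+\log3)$ always, so that (c) gives
\[
 \pr(W=w)\le\frac{(L+1)e^{k(\Gamma+\log3)}}{\#\cD^*}
 \le\frac{e^{2\Gamma k}}{\#\cD}.
\]
This completes the proof.
\ep

\begin{corollary}\label{atom}
If an interval system satisfies the hypotheses of Lemma~\ref{lowering},
then $\rho\le24\,\Gamma k\,2^{-k/\Gamma}$.
\end{corollary}

\proof
Apply \eqref{tail} to~$Y^*$ with $Q=2$, and to~$W$ with $Q=e^{2\Gamma k}$. This
gives
$2^{k/\Gamma}\le8\rho^{-1}(\log800+2\Gamma k)\le24\Gamma k/\rho$.
\ep

\section{The Bernoulli variables on the geodesic}\label{bits}

We first specify how ties are broken. Enumerate the edges of~$\Z^d$, and
let $\eta_e:=2^{-i}$ if $e$ is the $i$-th edge. The \emph{score} of a
path~$\sigma$ is
\[
 \widehat T(\sigma):=\Bigl(\sum_{e\in\sigma}\omega_e,\ \sum_{e\in\sigma}\eta_e\Bigr),
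\]
and scores are ordered lexicographically. A path is \emph{optimal} if no
path with the same endpoints has a smaller score. Optimal paths are
self-avoiding, they are geodesics, and their subpaths are optimal. Distinct
self-avoiding paths with the same endpoints have distinct scores, so that,
whatever the weights, at most one optimal path joins two given vertices.
Because $\nu\{0\}<p_c$, almost surely only finitely many self-avoiding paths
from~$0$ have passage time below any given bound (Kesten~1986,
Proposition~5.8). Hence an optimal path from~$0$ to~$x$ exists almost
surely, and this is the path~$\pi$. It has at least $n=\|x\|_1$ edges.

Fix an admissible~$h$. Let $\nu_0$ be half the minimum of the measures $\nu$ and
$\nu(\cdot+h)$, and let $\nu_1:=\nu_0(\cdot-h)$. Then $\nu_0\ne0$ and
$\nu_0+\nu_1\le\nu$. Take independent pairs $(Z_e,M_e)$, with $M_e\in\{0,1\}$,
such that
\[
 \pr(Z_e\in\cdot\,,\,M_e=1)=2\nu_0,\qquad
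 \pr(Z_e\in\cdot\,,\,M_e=0)=\nu-\nu_0-\nu_1 .
\]
Let $Y_e$ be the product of~$M_e$ and a further independent fair Bernoulli
variable. The weights can then be realized as
\[
 \omega_e=Z_e+hY_e .
\]

Consider a fixed self-avoiding path~$\sigma$ from~$0$ to~$x$, with vertices
$\sigma_0,\ldots,\sigma_m$ and edges $e_1,\ldots,e_m$, and write $\sigma[i,j]$ for
its subpath from $\sigma_i$ to~$\sigma_j$. Let $\cG_\sigma$ be the sigma-field
generated by all the $(Z_e,M_e)$ and by the~$Y_e$ with $e\notin\sigma$. Given
$\cG_\sigma$, the vector $Y^\sigma:=(Y_{e_1},\ldots,Y_{e_m})$ is uniform on the
subcube
\[
 \cC_\sigma:=\{y\in\{0,1\}^m:\ y_t\le M_{e_t}\mbox{ for all } t\}.
\]
Let $\cD_\sigma$ be the $\cG_\sigma$-measurable set of those $y\in\cC_\sigma$ for
which $\sigma$ is optimal when $Y^\sigma$ is replaced by~$y$. Finally, let $\cF$ be
generated by the events $\{\pi=\sigma\}\cap G$, where $\sigma$ ranges over the
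countably many possible paths and $G\in\cG_\sigma$. The path~$\pi$ and all the
weights off~$\pi$ are $\cF$-measurable.

\begin{lemma}\label{structure}
Almost surely, $\cD_\pi$ is an interval system, and the conditional
distribution of~$Y^\pi$ given~$\cF$ is uniform on~$\cD_\pi$.
\end{lemma}

\proof
The second statement holds because $\{\pi=\sigma\}=\{Y^\sigma\in\cD_\sigma\}$. For the
first, call a self-avoiding path a bypass if it joins two vertices
of~$\sigma$ and shares no edge with~$\sigma$. We claim that $\sigma$ is optimal if
and only if
\begin{equation}\label{bypass}
 \widehat T(\sigma[i,j])\le\widehat T(\beta)
 \quad\mbox{for all $i<j$ and all bypasses $\beta$ joining $\sigma_i$ and $\sigma_j$}.
\end{equation}
The condition is necessary, since subpaths of optimal paths are optimal.
Conversely, any self-avoiding path from~$0$ to~$x$ splits into bypasses and
edges of~$\sigma$. Put $\phi(i):=\widehat T(\sigma[0,i])$. Under~\eqref{bypass}, a
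piece leading from $\sigma_i$ to~$\sigma_j$ has score at least $\phi(j)-\phi(i)$,
this being trivial if $j<i$. Adding over the pieces gives a score of at
least~$\phi(m)$, and the claim follows.

In~\eqref{bypass}, the right side does not depend on~$y$, and the left side is
an increasing function of $\sum_{t=i+1}^jy_t$. Each inequality is thus an
upper bound on the sum over an interval, and so is each of the constraints
defining~$\cC_\sigma$. Hence $\cD_\sigma$ has the form~\eqref{interval} whenever it
is not empty.
\ep

It remains to check the two conditions in~\eqref{hyp}. The second is where
the polynomial growth of the lattice enters.

\begin{lemma}\label{cut}
If $\cA_z$ and $\cB_z$ are the projections of~$\cD_\pi$, then
\[
 \ex\sum_{z=1}^n\frac{\#\cA_z\,\#\cB_z}{\#\cD_\pi}\le(2n+1)^d .
\]
\end{lemma}

\proof
Fix $\sigma$ and~$z$, and write $\cA_z^\sigma$ and $\cB_z^\sigma$ for the projections
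of~$\cD_\sigma$. Since $\pr(\pi=\sigma\mid\cG_\sigma)=\#\cD_\sigma/\#\cC_\sigma$, the
event $\{\pi=\sigma\}$ contributes
\[
 \ex\,\frac{\#\cA_z^\sigma\,\#\cB_z^\sigma}{\#\cC_\sigma}
 =\pr\bigl(Y^\sigma\in\cA_z^\sigma\times\cB_z^\sigma\bigr)
\]
to the expectation of the $z$-th term. Suppose that $Y^\sigma=(y,y')$, with
$y\in\cA_z^\sigma$ and $y'\in\cB_z^\sigma$. Because $\cD_\sigma$ is a down-set, it
contains $(y,0)$. For the weights corresponding to $(y,0)$, the path~$\sigma$
is optimal, and hence so is $\sigma[0,z]$. Passing from $(y,0)$ to $(y,y')$
lowers no weight, and alters none on $\sigma[0,z]$. Thus $\sigma[0,z]$ is optimal
for the actual weights. The same argument, starting from $(0,y')$, applies
to $\sigma[z,m]$.

The expectation in the lemma is therefore at most the mean number of pairs
$(\sigma,z)$, with $z\le n$, for which both $\sigma[0,z]$ and $\sigma[z,m]$ are
optimal. Such a pair is determined by the weights and the vertex~$\sigma_z$,
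and $\|\sigma_z\|_1\le n$. So there are never more than $(2n+1)^d$ of them.
\ep

For the first condition, we use the pattern theorem of Jacquet~(2023,
Theorem~1.5), for a pattern consisting of a single edge. It states that, if
\eqref{useful} holds and $\nu(A)>0$, then there are positive constants
$\beta_0,\beta_1,\beta_2$ such that, for all vertices $u$ and~$v$,
\begin{equation}\label{pattern}
 \pr\left(\begin{array}{c}
 \mbox{some geodesic from $u$ to $v$ has fewer than}\\
 \mbox{$\beta_0\|u-v\|_1$ edges with weight in $A$}
 \end{array}\right)\le\beta_1e^{-\beta_2\|u-v\|_1}.
\end{equation}

\begin{lemma}\label{ones}
Let $\ell:=\lceil(\log n)^2\rceil$ and $L:=(2\ell+1)^d$. If $n$ is large enough,
then, with probability at least $1-1/n$, every $L$ consecutive edges among
the first~$n$ edges of~$\pi$ include one with $Y_e=1$.
\end{lemma}

\proof
Given all the weights, which determine~$\pi$, the $Y_e$ are independent, and
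$Y_e=1$ with probability $f(\omega_e)$, where $f:=d\nu_1/d\nu$. Choose
$\varepsilon>0$ so that $A:=\{f\ge\varepsilon\}$ has $\nu(A)>0$.

A stretch of $L$ edges of~$\pi$ has $L+1$ distinct vertices. It thus contains
a geodesic between two vertices $u$ and~$v$ with $\|u-v\|_1>\ell$. If the
stretch lies within the first~$n$ edges, then both vertices are in $[-n,n]^d$.
By~\eqref{pattern}, outside an event of probability
$(2n+1)^{2d}\beta_1e^{-\beta_2\ell}$, every such stretch has at least $\beta_0\ell$
edges with weight in~$A$. When this is so, the conditional probability that
one of the stretches has $Y_e=0$ throughout is at most
$n(1-\varepsilon)^{\beta_0\ell}$. Both bounds are $o(1/n)$.
\ep

\section{Main theorem}\label{main}

We can now combine Sections \ref{down} and~\ref{bits}. Recall that
$n=\|x\|_1\ge1$ and that $\alpha=10^{-6}/d$. Constants denoted by~$C$ may depend on
$\nu$, $d$ and~$h$, but not on~$x$.

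\begin{theorem}\label{Th-1}
Assume~\eqref{useful}, and let $h$ be admissible. Then $T=T_0+hS$, where $T_0$ is
$\cF$-measurable and $S$ is integer valued, with a log-concave conditional
distribution given~$\cF$. Moreover,
\[
 \ex\max_s\pr(S=s\mid\cF)\le Cn^{-\alpha}.
\]
\end{theorem}

\proof
Take $T_0:=\sum_{e\in\pi}Z_e$ and $S:=|Y^\pi|$. The log-concavity follows from Lemmas
\ref{logconcave} and~\ref{structure}. For the estimate, we may suppose that $n$
is large. Let $L$ be as in Lemma~\ref{ones}, and let $k$ be the largest integer
with $LN^k\le n$. Then $k\sim\log n/\log256$, and so $\log(2L+2)\le k$. Choose
$\Lambda:=9d$, making $\Gamma=46080\,d$. Since $(d+1)\log256<9d-\log2$ for all
$d\ge2$, we have
\[
 n(2n+1)^d\le2^{-k-1}e^{\Lambda k}
\]
for large~$n$. By Lemma~\ref{cut} and Markov's inequality, $\cD_\pi$ therefore
violates the second condition in~\eqref{hyp} with probability at most~$1/n$.
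By Lemma~\ref{structure}, the ratio $\#\cD_\pi^*/\#\cD_\pi$ is the conditional
probability, given~$\cF$, that $Y^\pi$ has a one in every leaf. Hence, by
Lemma~\ref{ones} and Markov's inequality, the first condition is violated with
probability at most~$2/n$. Corollary~\ref{atom} now gives
\[
 \ex\max_s\pr(S=s\mid\cF)\le\frac3n+24\,\Gamma k\,2^{-k/\Gamma}
 =n^{-(1+o(1))/(8\Gamma)} .
\]
As $8\Gamma<10^6d$, the theorem is proved.
\ep

\begin{theorem}\label{Th-2}
Assume~\eqref{useful}. Then, for every $h\in H$,
\begin{equation}\label{shift}
 \dtv\bigl(\law(\pi,T+h),\law(\pi,T)\bigr)\le Cn^{-\alpha}.
\end{equation}
If $\nu$ is purely atomic and $h\notin H$, the distance in~\eqref{shift} equals~$1$
for every~$x$.
\end{theorem}

\proof
If $h$ is admissible, condition on~$\cF$, and use \eqref{tvrho} and
Theorem~\ref{Th-1}. The distance in~\eqref{shift} is an even and subadditive
function of~$h$, so that the bound extends to~$H$.

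Suppose now that $\nu$ is purely atomic, and let $a$ be one of its atoms. Almost
surely, every weight belongs to $a+H$. Hence $T\in a|\pi|+H$, where $|\pi|$ is the
number of edges of~$\pi$. If $h\notin H$, then $T+h$ does not lie in this coset.
\ep

\begin{corollary}\label{cor}
Assume~\eqref{useful}.
\begin{itemize}
\item[{\rm(i)}] Suppose that the weights are integers, and that the differences
of their possible values have greatest common divisor~$1$. Then, uniformly in
$q\ge1$,
\[
 \sum_{t\in\Z}\Bigl|\pr(T=t)-\frac1q\,\pr(t\le T<t+q)\Bigr|\le Cqn^{-\alpha}.
\]
The pair $(\pi,\,T\bmod q)$ is within $Cqn^{-\alpha}$ in total variation of a
pair consisting of~$\pi$ and an independent uniform residue.
\item[{\rm(ii)}] If $\nu$ has an absolutely continuous component, then the pair
$(\pi,\,T\bmod1)$ is within $o(1)$ in total variation of a pair consisting
of~$\pi$ and an independent uniform variable on~$[0,1)$.
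\item[{\rm(iii)}] If $H\ne\{0\}$, then
$\sup_t\pr(t\le T\le t+\lambda)\le C\lambda n^{-\alpha}$ for all $\lambda\ge1$.
\end{itemize}
\end{corollary}

\proof
For (i), we have $1\in H$. Let $G$ be uniform on $\{0,\ldots,q-1\}$, independent
of the weights. By~\eqref{shift} and subadditivity, $\law(\pi,T-G)$ is within
$Cqn^{-\alpha}$ of $\law(\pi,T)$. Now $\pr(T-G=t)=q^{-1}\pr(t\le T<t+q)$, and
$(T-G)\bmod q$ is uniform and independent of~$\pi$. For~(ii), take $G$ uniform
on $[0,1)$ instead, and use~\eqref{shift} with $H=\R$, together with dominated
convergence. Part~(iii) follows from Theorem~\ref{Th-1}, because an interval of
length~$\lambda$ contains at most $1+\lambda/h$ points of $T_0+h\Z$.
\ep

Part~(i) settles the parity question of Section~\ref{intro} for all weights in
$\{1,2\}$ that satisfy~\eqref{useful}. It also shows that the point
probabilities of~$T$ are determined, up to a vanishing total error, by the
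probabilities of intervals of length $o(n^{\alpha})$.

The closest earlier result is the planar bound of Elboim~(2024), which
corresponds to part~(iii). His proof perturbs the weights in annuli around the
origin. In the plane, each dyadic scale then makes a comparable contribution,
and this is the source of the logarithmic rate. Our perturbation is confined
to the geodesic, so the dimension appears only through the count in
Lemma~\ref{cut}. As a by-product, part~(iii) gives~\eqref{smallball} with a
polynomial rate for all $d\ge2$, and shows that the variance of~$T$ grows at
least like~$n^{2\alpha}$. A bound of that kind does not by itself yield
\eqref{shift}, or parts (i) and~(ii). For these, it is essential that the
spread is present in the \emph{conditional} distribution, which is
log-concave.

For periodic weights, there is a difference between the pair $(\pi,T)$ and $T$
alone. Suppose that the weights are integers, that $H=g\Z$, and that $a$ is a
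possible weight. Theorem~\ref{Th-2} says that the multiples of~$g$ are precisely
the shifts under which $\law(\pi,T)$ is asymptotically invariant. Since
$|\pi|\equiv n\pmod2$, we have
\[
 T\in an+\gcd(g,2a)\,\Z .
\]
If $g$ divides~$2a$, the same shifts are thus the only ones for $\law(T)$. For
instance, weights in $\{1,3\}$ force $T\equiv n\pmod2$, and \eqref{shift} holds
with $h=2$. For weights in $\{1,4\}$, on the other hand, we obtain invariance under
multiples of~$3$, whereas $T\equiv|\pi|\pmod3$ is a function of the geodesic.
We have not shown that this residue is asymptotically uniform, which would
require a perturbation that changes the path.

There are two further limitations. If $\nu$ is singular with respect to all its
non-trivial translates, then $H=\{0\}$, and our theorems give no information.
Also, the exponent~$\alpha$ is surely far from the truth: in the plane, the
predicted fluctuations suggest a rate of $n^{-1/3}$ in~\eqref{shift}.

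\section*{References}
\begingroup
\small\parindent0pt\parskip3pt

Ahlberg, D. \& de la Riva, D. (2023). Is `being above the median' a noise
sensitive property? Preprint.

Ahlswede, R. \& Daykin, D.~E. (1978). An inequality for the weights of two
families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw.
Gebiete} {\bf43}, 183--185.

Auffinger, A., Damron, M. \& Hanson, J. (2017). \emph{50 Years of First-Passage
Percolation}. American Mathematical Society.

Barbour, A.~D. \& Xia, A. (1999). Poisson perturbations. \emph{ESAIM Probab.
Statist.} {\bf3}, 131--150.

Bates, E. \& Chatterjee, S. (2020). Fluctuation lower bounds in planar random
growth models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf56},
2406--2427.

van den Berg, J. \& Kesten, H. (1993). Inequalities for the time constant in
first-passage percolation. \emph{Ann. Appl. Probab.} {\bf3}, 56--80.

Chatterjee, S. (2019). A general method for lower bounds on fluctuations of
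random variables. \emph{Ann. Probab.} {\bf47}, 2140--2171.

Damron, M., Hanson, J., Houdr\'e, C. \& Xu, C. (2020). Lower bounds for
fluctuations in first-passage percolation for general distributions.
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf56}, 1336--1357.

Dekking, F.~M. \& Host, B. (1991). Limit distributions for minimal displacement
of branching random walks. \emph{Probab. Theory Related Fields} {\bf90},
403--426.

Elboim, D. (2024). Small ball probabilities for the passage time in planar
first-passage percolation. arXiv:2406.10971.

Jacquet, A. (2023). Geodesics cross any pattern in first-passage percolation
without any moment assumption and with possibly infinite passage times.
arXiv:2310.04091.

Kesten, H. (1986). Aspects of first passage percolation. \emph{Lecture Notes in
Math.} {\bf1180}, 125--264. Springer.

McDonald, D.~R. (1979). On local limit theorem for integer-valued random
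variables. \emph{Theory Probab. Appl.} {\bf24}, 613--619.

Mineka, J. (1973). A criterion for tail events for sums of independent random
variables. \emph{Z. Wahrsch. Verw. Gebiete} {\bf25}, 163--170.

Newman, C.~M. \& Piza, M.~S.~T. (1995). Divergence of shape fluctuations in two
dimensions. \emph{Ann. Probab.} {\bf23}, 977--1005.

Pemantle, R. \& Peres, Y. (1994). Planar first-passage percolation times are not
tight. In \emph{Probability and Phase Transition}, 261--264. Kluwer.

R\"ollin, A. (2005). Approximation of sums of conditionally independent variables
by the translated Poisson distribution. \emph{Bernoulli} {\bf11}, 1115--1128.

Sheffield, S. (2005). Random surfaces. \emph{Ast\'erisque} {\bf304}.

Zhang, Y. (2008). Shape fluctuations are different in different directions.
\emph{Ann. Probab.} {\bf36}, 331--362.

\endgroup

\end{document}
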